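\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{conj}{Conjecture}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}

\begin{document}
\title[A Lagrangian plane with no quantization]{A counterexample to Kontsevich's conjecture on the quantization of Lagrangian subvarieties}
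\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich conjectured that every smooth closed connected Lagrangian subvariety
$L\subset T^*\Af^n$ with $H_1(L,\ZZ)=0$ is the support modulo $p\gg 0$ of a holonomic
module over the Weyl algebra $A_n$. We disprove this for every $n\geq 2$. Our $L$ is
isomorphic to $\Af^n$, and it supports no nonzero module, whatever multiplicity is
allowed. We also exhibit, for every $n\geq2$, a Poisson endomorphism of the polynomial
algebra in $2n$ variables that comes from no endomorphism of $A_n$. Both proofs
compare the center of the reduction modulo $p$ with principal symbols in
characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

Reduction modulo a large prime turns modules and endomorphisms of the complex Weyl
algebra $A_n$ into objects of symplectic geometry, and a basic problem is to decide
which geometric objects arise in this way. In characteristic $p$ the center of the
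Weyl algebra is the ring of functions on a copy of $T^*\Af^n$. A finitely generated
$A_n$-module therefore has a $p$-support, the support of its reduction over this
center. Bitoun \cite{Bi} proved that the $p$-support of a holonomic module is
Lagrangian for $p\gg0$; see also Van den Bergh \cite{V}. In the opposite direction
Kontsevich \cite{K} made the following conjecture, which we state for the affine space.

\begin{conj}
Let $L\subset T^*\Af^n_{\CC}$ be a smooth closed connected Lagrangian subvariety with
$H_1(L,\ZZ)=0$. Then there is a unique holonomic $A_n$-module whose $p$-support, for
$p\gg0$, is the Frobenius twist of $L$ with multiplicity one.
\end{conj}

For $n=1$ such a module exists by the Abhyankar--Moh theorem \cite{AM}. For graphs of
symplectomorphisms, the conjecture belongs to the program of Belov-Kanel and
Kontsevich \cite{BK1} on automorphisms of $A_n$. The closest earlier work is that of
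Dodd \cite{D}. For exact Lagrangians with $H^1_{dR}(L)=0$, he relates the existence of
a module of multiplicity one to a condition on a new invariant, the monodromy divisor.
We do not use \cite{D}, and we have not computed that invariant for our example. We
know of no earlier counterexample in which $L$ is an affine space, or in which higher
multiplicities are excluded.

Our main theorem shows that the conjecture fails in every dimension $n\geq 2$. We
write $x_i,\xi_i$ for the coordinates on $T^*\Af^n$. The remaining terminology is
explained at the end of this section and in Definition \ref{model}.

\begin{theorem}\label{main}
Let $n\geq 2$, and let $L\subset T^*\Af^n$ be the image of the map
$\iota:(s,t,t_3,\dots,t_n)\mapsto(x,\xi)$ given by
$$x=(s^2,\ s^5,\ 0,\dots,0),\qquad
\xi=\left(\tfrac12 s(3-5s^2t),\ t,\ t_3,\dots,t_n\right).$$
Then $L$ is a smooth closed Lagrangian subvariety isomorphic to $\Af^n$. If $M$ is any
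nonzero finitely generated $A_n$-module, with a model over a ring $S$, then
$\supp M_{\kk}\not\subset L_{\kk}$ for almost all base changes $S\to\kk$.
\end{theorem}

Since $L$ is defined over $\QQ$, its reductions coincide with their Frobenius twists.
Thus no hypothesis on $L$ as an abstract variety can repair the conjecture, unless it
excludes the affine space itself.

Following \cite{BK1}, call a symplectomorphism of $T^*\Af^n$ tame if it is a
composition of linear symplectic maps and maps $(x,\xi)\mapsto(x,\xi+dF(x))$ with
$F\in\CC[x]$. The theorem has the following geometric consequence.

\begin{cor}\label{tame}
The subvariety $L$ is the image of a linear subspace under a polynomial automorphism
of $\Af^{2n}$. It is not the image of a linear subspace under any tame
symplectomorphism.
\end{cor}

Our second theorem treats the same problem for endomorphisms. Let $P_n=\CC[x,\xi]$, with
the standard Poisson bracket $\{\xi_i,x_j\}=\delta_{ij}$. Tsuchimoto \cite{Ts} and
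Belov-Kanel and Kontsevich \cite{BK2} showed that an endomorphism of $A_n$ induces a
Poisson endomorphism of the center modulo $p\gg0$. Long \cite{L} recently found a
noninvertible Poisson endomorphism of $P_2$, and built from it a noninvertible
endomorphism of $A_4$. If the correspondence conjectured in \cite{BK1} extended from
automorphisms to endomorphisms, every such map would lift to $A_2$ itself. It does not
extend.

\begin{theorem}\label{endo}
For every $n\geq2$ there is a Poisson endomorphism $\Phi$ of $P_n$, defined over $\QQ$,
with the following property. If $\phi$ is an endomorphism of $A_n$, defined over a
finitely generated ring $S\subset\CC$, then for almost all base changes $S\to\kk$ the
restriction of $\phi_{\kk}$ to the center is different from $\Phi_{\kk}$.
\end{theorem}

This does not decide whether $A_2$ has some other noninvertible endomorphism.

Theorem \ref{main} rests on the following statement in characteristic zero, where
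$\Ch(M)$ is the characteristic variety for the filtration by order.

\begin{prop}\label{key}
Let $M$ be a finitely generated $A_n$-module, $n\geq 2$. If the polynomials
$$4\xi_1^2-25x_1^3\xi_2^2,\qquad x_2^2-x_1^5,\qquad x_3,\ \dots,\ x_n$$
vanish on $\Ch(M)$, then $M=0$.
\end{prop}

This is a case of a phenomenon familiar from Kashiwara's index theorem \cite{Ka}: the
conormal variety of a cusp is not by itself a characteristic variety. We include a
direct proof. The new observation is that a smooth Lagrangian affine space can have
such a conormal variety as its cone at infinity.

We share the use of reduction modulo $p$ with Tikaradze's work on fixed rings \cite{T}. There, an algebra
in characteristic zero is studied through the spectrum of its center modulo $p\gg0$,
and the conclusion is drawn from the absence of certain \'etale coverings. Here the
last step is that the covering $s\mapsto s^2$ is not \'etale at the origin.

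We fix some conventions. For a finitely generated ring $S\subset\CC$, a base change
$S\to\kk$ is a homomorphism to an algebraically closed field of characteristic $p>0$. A
statement holds for \emph{almost all} base changes if, for some $0\neq f\in S$, it holds
for all those that factor through $S[f^{-1}]$. We identify $\kk[x,\xi]$ with the center
of $A_n(\kk)$ by the $\kk$-algebra isomorphism
$$H\longmapsto H^{[p]}=H(x_1^p,\dots,x_n^p,\partial_1^p,\dots,\partial_n^p).$$
Under this identification, the bracket obtained by dividing commutators of lifts by $p$
is the negative of the standard one \cite[Section 5]{BK1}.

\section{Some results on supports and symbols modulo $p$}

This section contains two lemmas that carry information from the center back to
characteristic zero. For a nonzero polynomial $H(x,\xi)$, let $\deg_\xi H$ be its
degree in $\xi$, and let $\overline H$ be its homogeneous component of that degree in
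$\xi$.

\begin{defin}\label{model}
A \emph{model} of a finitely generated $A_n$-module $M$ consists of a finitely
generated ring $S\subset\CC$ and a finitely generated $A_n(S)$-module $M_S$ with
$M_S\otimes_S\CC\cong M$. For a base change $S\to\kk$ we put $M_{\kk}=M_S\otimes_S\kk$.
The \emph{$p$-support} $\supp M_{\kk}\subset\spec\kk[x,\xi]$ is the support of $M_{\kk}$
as a finitely generated module over the center of $A_n(\kk)$.
\end{defin}

The first lemma is the easy half of the known comparison between $p$-supports and
characteristic varieties (cf.\ \cite{Bi}, \cite{V}).

\begin{lemma}\label{symbol}
Let $M_S$ be a model of $M$, and let $0\neq H\in\ZZ[x,\xi]$. Suppose that $\overline H$
does not vanish identically on $\Ch(M)$. Then, for almost all base changes $S\to\kk$,
the polynomial $H$ does not vanish identically on $\supp M_{\kk}$.
\end{lemma}

\begin{proof}
Fix finitely many generators of $M_S$, and let $F_j$ be the span of their images under
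operators of order at most $j$. Then $G=\Gr M_S$ is a finitely generated
$S[x,\xi]$-module. By generic flatness we may assume, after inverting an element of
$S$, that $G$ is flat over $S$. All the modules $F_j/F_{j-1}$ and $M_S/F_j$ are then flat.
So, for any field $E$ over $S$, the spaces $F_j\otimes_SE$ form a good filtration of
$M_S\otimes_SE$, with associated graded module $G\otimes_SE$.

Let $Y$ be the open part of the support of $G$ on which $\overline H\neq0$. By
assumption $Y_{\CC}$ is nonempty. By Chevalley's theorem the image of $Y$ in $\spec S$
contains a nonempty open set, so $Y_{\kk}$ is nonempty for almost all base changes.

Take such a base change, and suppose that $H$ vanishes on $\supp M_{\kk}$. Then
$(H^{[p]})^m$ annihilates $M_{\kk}$ for some $m$. This operator has order at most
$pm\deg_\xi H$. Since $H$ has integer coefficients, its symbol in that degree is
$$\overline H(x^p,\xi^p)^m=\overline H(x,\xi)^{pm}.$$
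Hence a power of $\overline H$ annihilates $G\otimes_S\kk$. So $Y_{\kk}$ is empty, a
contradiction.
\end{proof}

\begin{lemma}\label{order}
Let $0\neq Q\in A_n(S)$ and $0\neq H\in\QQ[x,\xi]$. If $\ord Q\neq\deg_\xi H$, then
$Q^p\neq H^{[p]}$ in $A_n(\kk)$ for almost all base changes $S\to\kk$.
\end{lemma}

\begin{proof}
Invert in $S$ the denominators of $H$, a nonzero coefficient of $\overline H$, and a
nonzero coefficient of the principal symbol of $Q$. As $\Gr A_n(\kk)$ is a domain, the
two operators then have orders $p\ord Q$ and $p\deg_\xi H$.
\end{proof}

\section{Description of $L$ and $\Phi$}

We first check the geometric assertions about $L$.

\begin{lemma}\label{plane}
There is a polynomial coordinate system on $\Af^{2n}$, defined over $\ZZ[1/6]$, in which
$\iota$ is the inclusion of a coordinate subspace. Moreover,
$\iota^*(\sum\xi_i\,dx_i)=d(s^3)$. In particular, $L$ is a smooth closed Lagrangian
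subvariety isomorphic to $\Af^n$.
\end{lemma}

\begin{proof}
Define polynomials $\sigma,\eta$ by
$$\begin{pmatrix}9\sigma\\ \eta\end{pmatrix}=
\begin{pmatrix}3+5x_1\xi_2&25\xi_2^2\\ -x_1^2&3-5x_1\xi_2\end{pmatrix}
\begin{pmatrix}2\xi_1\\ x_2\end{pmatrix}.$$
The matrix has entries in $\ZZ[x_1,\xi_2]$ and determinant $9$. Hence
$\sigma,\xi_2,\eta,x_1$ are coordinates on $T^*\Af^2$ over $\ZZ[1/6]$, and so are
$\sigma,\xi_2,\eta,x_1-\sigma^2$. We compute
\begin{align*}
\iota^*(9\sigma)&=s(3+5s^2t)(3-5s^2t)+25s^5t^2=9s,\\
\iota^*\eta&=-s^5(3-5s^2t)+(3-5s^2t)s^5=0.
\end{align*}
So the four new coordinates pull back to $s,t,0,0$. The remaining coordinates
$x_i,\xi_i$, $i\geq3$, pull back to $0,t_i$. Finally,
\[\iota^*\Big(\sum\xi_i\,dx_i\Big)=s^2(3-5s^2t)\,ds+5s^4t\,ds=d(s^3).\qedhere\]
\end{proof}

The following polynomials with integer coefficients vanish on $L$, and on $L_{\kk}$ for
$p>3$:
\begin{equation}\label{equations}
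H_1=4\xi_1^2-x_1(3-5x_1\xi_2)^2,\qquad H_2=x_2^2-x_1^5,\qquad H_i=x_i\quad(3\leq i\leq n).
\end{equation}
Their top components $\overline H_1,\dots,\overline H_n$ are exactly the polynomials of
Proposition \ref{key}.

We turn to $\Phi$, for whose construction we claim no novelty. Up to rescaling, the map
$(r,u,v)$ below is the counterexample to the Jacobian conjecture announced by Alp\"oge
in 2026, in its known description by a root of a cubic. The idea of turning it into a
Poisson endomorphism in four variables is due to Long \cite{L}. We verify everything
that we use.

In $\QQ[a,y,z]$ put $b=1+ay$, $c=1-\frac32ay+a^2z$, and
$$r=ac,\qquad u=\frac{1+2b-3b^2c}{a},\qquad v=\frac{b(1+b-2b^2c)}{a^2}.$$
Since $b^2c\equiv1+\frac12ay \pmod{a^2}$, both $u$ and $v$ are polynomials. In terms of
$w=1/a$ and $\theta=-b/a=-w-y$, they are given by
\begin{equation}\label{uv}
u=w-2\theta-3r\theta^2,\qquad v=-w\theta+\theta^2+2r\theta^3.
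\end{equation}
It follows that $dv+\theta\,du\equiv-w\,d\theta$ modulo $dr$. Therefore
\begin{equation}\label{jacobian}
dr\wedge du\wedge dv=-w\,dr\wedge dw\wedge d\theta
=-a^{-3}\,dr\wedge da\wedge dy=-da\wedge dy\wedge dz.
\end{equation}
Thus $(r,u,v)$ is an \'etale map $\Af^3\to\Af^3$. It has degree three, because
$\QQ(a,y,z)=\QQ(r,u,\theta)$ and $v=-(r\theta^3+\theta^2+u\theta)$.

\begin{lemma}\label{Phi}
For $n\geq2$ there is a Poisson endomorphism $\Phi$ of $P_n$, defined over $\QQ$, such
that
$$\deg_\xi\Phi(x_2)=2,\qquad\deg_\xi\Phi(\xi_2)=3,\qquad
\deg_\xi\Phi(x_i)=0\quad(i\neq2).$$
\end{lemma}

\begin{proof}
It suffices to treat $n=2$, since we can extend $\Phi$ by the identity on the other
variables. Let $B=\QQ[a,y,z,\rho]$. By \eqref{jacobian}, the partial derivatives with
respect to $r,u,v,\rho$ extend to commuting derivations of $B$. Hence
$$\{f,g\}=f_\rho g_r-f_rg_\rho+f_vg_u-f_ug_v$$
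is an everywhere nondegenerate Poisson bracket on $B$. The assignment
$$x_1\mapsto r,\qquad\xi_1\mapsto\rho,\qquad x_2\mapsto u,\qquad\xi_2\mapsto v$$
is a Poisson homomorphism $\Phi:\QQ[x,\xi]\to B$. We now identify $B$ with $\QQ[x,\xi]$.

Put $q=y-\frac23az$. Then $B=\QQ[a,q,z,\rho]$ and $r=a-\frac32a^2q$. For
$f,g\in\QQ[a,q,z]$, formula \eqref{jacobian} gives
$dr\wedge df\wedge dg=\{f,g\}\,da\wedge dq\wedge dz$. So
\begin{equation}\label{brackets}
\{a,q\}=0,\qquad\{z,a\}=-\tfrac32a^2,\qquad\{z,q\}=3aq-1.
\end{equation}
The derivations $D_1=\{\,\cdot\,,a\}$ and $D_2=\{\,\cdot\,,q\}$ therefore commute. They
kill $a$ and $q$, send $z$ into $\QQ[a,q]$, and send $\rho$ into $\QQ[a,q,z]$. So they
are locally nilpotent, and they define an action of $\mathbb G_a^2$ on $\spec B$ that
preserves the fibers of the map $(a,q)$.

By nondegeneracy, $D_1$ and $D_2$ are linearly independent at every point. Hence every
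orbit is open in its fiber. The geometric fibers are affine planes, so each is a single
orbit. The stabilizers are finite, hence trivial in characteristic zero. Thus the
action map $\mathbb G_a^2\times\{z=\rho=0\}\to\spec B$ is bijective on geometric points.
A bijective morphism of smooth varieties in characteristic zero is an isomorphism. So
$B=\QQ[a,q,\pi_1,\pi_2]$, with $D_i=\partial/\partial\pi_i$.

By the Jacobi identity, $\{\pi_1,\pi_2\}$ is killed by $D_1$ and $D_2$, so it lies in
$\QQ[a,q]$. Subtracting from $\pi_2$ an antiderivative of this polynomial with respect to
$a$, we arrange that $\{\pi_1,\pi_2\}=0$. Renaming $a,q,\pi_1,\pi_2$ as
$x_1,x_2,\xi_1,\xi_2$ now makes $\Phi$ a Poisson endomorphism.

It remains to compute the degrees. By \eqref{brackets}, the derivatives
$\partial z/\partial\xi_i$ are nonzero elements of $\QQ[x]$, so $\deg_\xi z=1$. Then
$\theta=-w-q-\frac23az$ has degree $1$ in $\QQ(x)[\xi]$, while $r$ and $w$ are nonzero
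elements of $\QQ(x)$. By \eqref{uv}, $\deg_\xi u=2$ and $\deg_\xi v=3$.
\end{proof}

\section{Proofs}

We use two standard facts about $D$-modules in characteristic zero. The first is
Kashiwara's equivalence: a $D$-module supported on a smooth closed subvariety is the
direct image of a $D$-module on that subvariety \cite[Theorem 1.6.1]{HTT}. The second is
Bernstein's inequality: $\dim\Ch(M)\geq n$ for every nonzero finitely generated
$A_n$-module $M$.

\begin{proof}[Proof of Proposition \ref{key}]
The module $M$ is supported on the curve
$$\Gamma=\{x_2^2=x_1^5,\ x_3=\dots=x_n=0\}=\{(s^2,s^5,0,\dots,0)\}.$$
Consider the zeroth direct image of $M$ under the projection to the $x_1$-line,
$$N=M\Big/\sum_{i\geq2}\partial_iM.$$
It is a module over $\CC\langle x_1,\partial_1\rangle$.

We claim that $N$ is finitely generated over $\CC[x_1]$. Choose a good filtration of
$M$, and give $N$ the image filtration. As a $\CC[x_1]$-module, $\Gr N$ is a quotient of
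$\Gr M/(\xi_2,\dots,\xi_n)\Gr M$. The latter is a finitely generated
$\CC[x,\xi_1]$-module. By hypothesis it is annihilated by powers of
$$\xi_1,\qquad x_2^2-x_1^5,\qquad x_3,\ \dots,\ x_n.$$
So it is finitely generated over $\CC[x_1]$, and the claim follows.

Thus $N$ is a vector bundle with connection on the whole line. In particular,
$N\otimes_{\CC[x_1]}\CC((x_1))$ has a basis annihilated by $\partial_1$.

Next we describe $N$ away from $x_1=0$. The curve $\Gamma^\circ=\Gamma\setminus\{0\}$ is
smooth and closed in $\{x_1\neq0\}$, and its coordinate ring is $\CC[s^{\pm1}]$ with
$s=x_2/x_1^2$. By Kashiwara's equivalence, $M[x_1^{-1}]$ is the direct image of a
$D$-module $N^\circ$ on $\Gamma^\circ$. Direct images are compatible with composition, so
$N[x_1^{-1}]$ is the direct image of $N^\circ$ under the finite \'etale map $x_1=s^2$.
In other words, $N[x_1^{-1}]\cong N^\circ$, with $x_1$ acting as $s^2$ and $\partial_1$
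acting as $(2s)^{-1}\partial_s$.

Multiplication by $s$ is therefore a $\CC[x_1^{\pm1}]$-linear operator $J$ on
$N[x_1^{-1}]$ satisfying
$$J^2=x_1,\qquad 2x_1[\partial_1,J]=J.$$
Write $J$ as a matrix over $\CC((x_1))$ in a basis annihilated by $\partial_1$. Each
entry $h=\sum h_jx_1^j$ satisfies $2x_1h'=h$, that is, $(2j-1)h_j=0$ for all $j\in\ZZ$.
So this matrix is zero. Since $J^2=x_1$, the bundle $N$ has rank zero.

Hence $N^\circ=0$, and $M$ is supported at the origin. The hypothesis now gives
$\Ch(M)\subset\{x=0,\ \xi_1=0\}$, a variety of dimension $n-1$. By Bernstein's
inequality, $M=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The geometric assertions are contained in Lemma \ref{plane}. Let $M\neq0$, and let
$H_1,\dots,H_n$ be the polynomials \eqref{equations}. By Proposition \ref{key}, some
$\overline H_i$ does not vanish identically on $\Ch(M)$. By Lemma \ref{symbol}, for almost
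all base changes $H_i$ does not vanish identically on $\supp M_{\kk}$. Since $H_i$
vanishes on $L_{\kk}$, we get $\supp M_{\kk}\not\subset L_{\kk}$.
\end{proof}

\begin{remark}
The obstruction cannot be seen one prime at a time. The form $\sum\xi_i\,dx_i$ is exact
on $L$, so the Azumaya algebra $A_n(\kk)$ splits on $L_{\kk}$ \cite[Section 8.1]{BK1}.
Thus for each $p>3$ there is an $A_n(\kk)$-module with support $L_{\kk}$ and
multiplicity one. The theorem says that these modules are not the reductions of a
single module in characteristic zero. Correspondingly, the equation $2x_1h'=h$ has the
solution $x_1^{(p+1)/2}$ in characteristic $p$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{tame}]
The first assertion is part of Lemma \ref{plane}. Suppose that the second fails. The
linear subspace in question is Lagrangian, so we may take it to be $\{\xi=0\}$. Then
there is a tame Poisson automorphism $g$ of $P_n$ such that the polynomials
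$g_i=g(\xi_i)$ generate the ideal of $L$.

Let $\hat g$ be the automorphism of $A_n$ given by the same word in the tame generators,
and let $S$ be a finitely generated ring over which this word is defined. By the
computation of the action of these generators on the center \cite[Section 7]{BK1}, for
almost all base changes we have
$$\hat g(\partial_i)^p=(g_i^{\mathrm{Fr}})^{[p]},$$
where $\mathrm{Fr}$ raises the coefficients to the $p$-th power.

The module $M=A_n/\sum A_n\hat g(\partial_i)$ is nonzero. Its reduction is annihilated
by these central elements, since they annihilate its generator. For almost all base
changes the $g_i$ cut out $L_{\kk}$. Since $L_{\kk}$ is defined over $\mathbb F_p$, so do
the $g_i^{\mathrm{Fr}}$. Hence $\supp M_{\kk}\subset L_{\kk}$, contrary to Theorem
\ref{main}.
\end{proof}

For Theorem \ref{endo} we need Painlev\'e's classical theorem: every local solution of
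$Y''=6Y^2+T$ extends to a meromorphic function of $T\in\CC$ \cite[Chapter 1]{GLS}. The
reduction of the relation $[V,U]=1$ to this equation in the next lemma is the well-known
computation of the string equation of type $(2,3)$; see \cite{Do}.

\begin{lemma}\label{string}
Let $K/C$ be an extension of fields of characteristic zero of transcendence degree one,
and let $\delta\neq0$ be a $C$-linear derivation of $K$. Then the ring of differential
operators $K[\delta]$ contains no elements $U,V$, of orders $2$ and $3$ respectively,
with $[V,U]=1$.
\end{lemma}

\begin{proof}
Suppose that $U,V$ exist. We may replace $K$ and $C$ by their algebraic closures, after
which $C=\ker\delta$. Multiplying $\delta$ by a square root of the leading coefficient of
$U$, we make $U$ monic. Write $g'=\delta(g)$ for $g\in K$. For a suitable
$\nabla\in\delta+K$ we have
$$U=\nabla^2+f,\qquad V=\alpha\nabla^3+\beta\nabla^2+\gamma\nabla+\epsilon,$$
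with coefficients in $K$ and $\alpha\neq0$.

The coefficients of $\nabla^4$ and $\nabla^3$ in $[V,U]$ are $-2\alpha'$ and
$-\alpha''-2\beta'$. So $\alpha,\beta\in C$. Replace $V$ by $\alpha^{-1}(V-\beta U)$, and
write the new operator as $\nabla^3+\gamma\nabla+\epsilon$. Then
$$\alpha^{-1}=[V,U]=(3f'-2\gamma')\nabla^2+(3f''-\gamma''-2\epsilon')\nabla
+(f'''+\gamma f'-\epsilon'').$$
After adding a constant to $U$, the vanishing of the first coefficient gives
$\gamma=\frac32f$. The second gives $\epsilon'=\frac34f''$. The third then gives
$f'''+6ff'=\kappa$, where $\kappa=4/\alpha\in C^{\times}$.

Put $\tau=f''+3f^2$. Then $\tau'=\kappa\neq0$, so $\tau$ is transcendental over $C$.
Hence $K$ is algebraic over $C(\tau)$, and $\delta=\kappa\,d/d\tau$. Thus $f$ is an
algebraic function of $\tau$ satisfying
\begin{equation}\label{PI}
\kappa^2\frac{d^2f}{d\tau^2}+3f^2=\tau.
\end{equation}
The constant $\kappa$ and the minimal polynomial of $f$ are defined over a countable
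algebraically closed subfield of $C$. Embedding that subfield in $\CC$, we obtain a
complex algebraic solution of \eqref{PI}.

Choose $\mu$ with $\mu^5=-2\kappa^4$. The substitution $\tau=\mu T$,
$f=-2\kappa^2\mu^{-2}Y$ turns \eqref{PI} into Painlev\'e's equation. So $f$ is both
algebraic and meromorphic on $\CC$, hence rational. If $f$ is bounded at infinity, then so
is the left side of \eqref{PI}. If $f$ has a pole of order $m\geq1$ at infinity, then the
left side has a pole of order $2m$ there. In neither case can it equal $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{endo}]
Take $\Phi$ from Lemma \ref{Phi}. If $\phi_{\kk}$ restricts to $\Phi_{\kk}$ on the center,
then
$$\phi_{\kk}(x_i)^p=\Phi(x_i)^{[p]},\qquad
\phi_{\kk}(\partial_i)^p=\Phi(\xi_i)^{[p]}\qquad(1\leq i\leq n).$$
By Lemma \ref{order}, this fails for almost all base changes unless
$$\ord\phi(x_2)=2,\qquad\ord\phi(\partial_2)=3,\qquad\ord\phi(x_i)=0\quad(i\neq2).$$
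We show that no endomorphism of $A_n$ has these orders.

Suppose that $\phi$ does. The elements $g_i=\phi(x_i)$, $i\neq2$, lie in $\CC[x]$. They
are algebraically independent, since $A_n$ is simple and so $\phi$ is injective. Choose
$g_2$ so that $g_1,\dots,g_n$ is a transcendence basis of $K=\CC(x)$, and put
$\delta_i=\partial/\partial g_i$. Then
$K[\partial_1,\dots,\partial_n]=K[\delta_1,\dots,\delta_n]$, with the same filtration by
order. An operator commutes with $g_i$ exactly when it does not involve $\delta_i$.

The operators $U=\phi(x_2)$ and $V=\phi(\partial_2)$ commute with $g_i$ for all $i\neq2$.
So they lie in $K[\delta_2]$, have orders $2$ and $3$, and satisfy $[V,U]=1$. This
contradicts Lemma \ref{string}, applied with $C=\CC(g_i:i\neq2)$.
\end{proof}

\end{document}
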